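\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Hom}{\operatorname{Hom}^{\bullet}}
\newcommand{\Ch}{\operatorname{Ch}}

\begin{document}

\title[The Quantum Chen-Ruan Ring of a Quotient Singularity]
{The Quantum Chen-Ruan Ring of \\ a Quotient Singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
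We describe the global structure of the equivariant quantum cohomology of $[\cc^n/G]$ for every finite subgroup $G\subset SL(n,\cc)$. The generating function of the Euler integrals of the obstruction bundles converges, and it extends meromorphically to the universal cover of an explicit hyperplane complement. Its continuation is governed by mutations in the derived category, and every monodromy transformation is, up to a scalar, an isometry of integral $K$-theory. We deduce that the hard Lefschetz hypothesis in the Bryan-Graber conjecture is necessary for every $G$.
\end{abstract}

\maketitle

\section{Introduction}

The structure constants of the Chen-Ruan ring \cite{CR1} are integrals of Euler classes of obstruction bundles, which are built from covers of a sphere with three branch points. Park and Poddar \cite{PP} evaluated them for the mirror quintic by means of the Riemann bilinear relations, and conjectured that their method identifies the bundle for any complex orbifold. A general formula for this bundle was later given in \cite{JKK}.

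The comparison with crepant resolutions proposed by Ruan \cite{Ru}, in the forms of \cite{BG,CIT,CoR}, asks for much more. One has to sum the Euler integrals over any number of branch points and then continue the sum analytically. The result should be a global K\"ahler moduli space, whose monodromy preserves integral $K$-theory and comes from derived equivalences (cf.\ \cite{Ir2}). The basic case is the local model $[\cc^n/G]$. For abelian $G$ there are hypergeometric formulas \cite{BC,CCIT,CIJ}. For nonabelian $G$, Tseng's theorem \cite{Ts} determines the formal series, but the global results known to us concern special families. These include binary dihedral groups \cite{Hu,BM} and symmetric products of the plane \cite{BG,PT}; see \cite{BGh} for predictions in the polyhedral case. All of these families have an explicit crepant resolution, which a general quotient singularity does not.

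In this paper we treat all finite groups in all dimensions, using neither a resolution nor a mirror. We show that quantum cohomology solves a Riemann-Hilbert problem whose jump is the matrix of Molien series of $G$. This has three consequences.
\begin{itemize}
\item[(i)] The potential converges. In canonical coordinates $u_1,\ldots,u_r$ it is meromorphic on the universal cover of the set where $u_i-u_j\notin2\pi\ii\zz$ for $i\neq j$. Along any path, its asymptotic solutions are the Gamma classes of a mutation of the McKay collection $\{\OO\otimes\rho\}$ (Theorem~\ref{thm:main}). The continuation exists in every genus (Corollary~\ref{cor:genus}).
\item[(ii)] Whenever the quantum connection returns to itself along a path, the monodromy is, up to a scalar, an isometry of integral $K$-theory (Theorem~\ref{thm:monodromy}). The twist in each spherical skyscraper sheaf $\OO_0\otimes\rho$ arises in this way (Theorem~\ref{thm:twist}).
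\item[(iii)] If the quantum products of $[\cc^n/G]$ and of a projective crepant resolution agree after a graded affine change of variables, as in the conjecture of Bryan and Graber \cite{BG}, then every $g\in G$ has the same age as $g^{-1}$ (Theorem~\ref{thm:HL}). That such an agreement can fail was found in a toric example in \cite{CIT}.
\end{itemize}
We do not prove Ruan's conjecture itself, or the derived McKay correspondence. Nor do we prove that every isometry in (ii) lifts to an autoequivalence; see Remark~\ref{rem:lift}.

Several of the ingredients are borrowed. The use of a Riemann-Hilbert problem, and its link with exceptional collections, follow Dubrovin's theory of conformal Frobenius manifolds \cite{Du} and the second Gamma conjecture \cite{GGI}. An equivariant version for projective space is in \cite{CV}. The Gamma class is Iritani's \cite{Ir1}, and its relation to quantum Riemann-Roch through Stirling's formula appears in \cite{CIT}. Helices were used for local Calabi-Yau threefolds in \cite{BS}. Once the equivariant parameter is fixed, our Frobenius manifold has no Euler field. Dubrovin's differential equation is therefore replaced by a difference equation, in the spirit of \cite{Bi,Bor,Kr}.

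\section{Preliminaries}

\subsection{Twisted Sectors}

Let $V=\cc^n$ with $n\geq2$, and let $G\subset SL(V)$ be finite. Write the eigenvalues of $g\in G$ as $e^{2\pi\ii f_a(g)}$, where $0\leq f_a(g)<1$. The degree shifting number, or age, is the integer $\iota(g)=\sum_af_a(g)$. Put $d(g)=\dim V^g$, so that
\begin{equation}\label{eq:age}
\iota(g)+\iota(g^{-1})=n-d(g).
\end{equation}
The torus $T=\cc^*$ acts on $V$ by scalars, with equivariant parameter $\lambda$.

Let $H$ be the space of class functions on $G$, and let $\delta_g$ be the characteristic function of the class of $g$. The equivariant Chen-Ruan cohomology of $[V/G]$ is $H[\lambda]$, where $\delta_g$ has complex degree $\iota(g)$. The nonzero pairings are
\begin{equation}\label{eq:pairing}
(\delta_g,\delta_{g^{-1}})=\lambda^{-d(g)}/|C(g)|,
\end{equation}
where $C(g)$ is the centralizer. Everything is homogeneous, so we lose nothing by setting $\lambda=1$. We do so until Section~\ref{sec:HL}.

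Let $\rho_1,\ldots,\rho_r$ be the irreducible representations of $G$, and let $\chi_i(g)$ be the trace of $g^{-1}$ on $\rho_i$. The $\chi_i$ are an orthonormal basis of $H$. They are the columns of an isometry $\Xi:\cc^r\to H$. Transposes are taken with respect to $(\;,\:)$ and the standard bilinear form on $\cc^r$. For $u\in\cc^r$ we write $U={\rm diag}(u_1,\ldots,u_r)$, and $I_{ij}$ denotes a matrix unit.

\subsection{Obstruction Bundle}

The moduli space $\overline{M}_{0,m}(BG)$ of admissible $G$-covers $\Sigma$ of genus zero curves carries vector bundles $\mathbb{V}^k$, $k=0,1$, with fibers $(H^k(\Sigma,\OO_\Sigma)\otimes V)^G$. The bundle $\mathbb{V}^1$ is the obstruction bundle. The Gromov-Witten invariants of $[V/G]$ (cf.\ \cite{CR2,Ts}) are
$$
\lan\delta_{g_1}\psi^{k_1},\ldots,\delta_{g_m}\psi^{k_m}\ran
=\int\frac{e_T(\mathbb{V}^1)}{e_T(\mathbb{V}^0)}\prod_j\psi_j^{k_j},
$$
where we integrate over the covers with monodromy classes $(g_1),\ldots,(g_m)$. For $t\in H$, the potential and the quantum product are given by
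$$
F(t)=\sum_{m\geq3}\frac1{m!}\lan t,\ldots,t\ran,\qquad
(a\star b,c)=\partial_a\partial_b\partial_cF.
$$
At $t=0$ we recover the Chen-Ruan product.

Define $L\in{\rm End}(H)[\nu][[t]]$ by
$$
(L(t,\nu)a,b)=(a,b)+\sum_{m\geq1}\sum_{k\geq0}\frac{(-\nu)^{k+1}}{m!}
\lan a\psi^k,b,t,\ldots,t\ran .
$$
This is the usual fundamental solution, with $\nu$ the inverse of the loop parameter. It satisfies
\begin{equation}\label{eq:L}
\partial_aL=-\nu\,a\star L,\qquad L(t,-\nu)^TL(t,\nu)=1,\qquad L(t,0)=1.
\end{equation}
By the string and dilaton equations, $t$ and $F$ are polynomials in the entries of the coefficients of $\nu,\nu^2,\nu^3$ in $L$. For instance, $t=-\partial_\nu L(t,0)\delta_1$.

\subsection{Quantum Riemann-Roch}

For $\nu\notin(-\infty,0]$, let $\Gamma^+(\nu)$ be the operator that multiplies $\delta_g$ by
$$
\Gamma^+_g(\nu)=\prod_{a=1}^n
\frac{\Gamma(\nu+1-f_a(g))}{\sqrt{2\pi}\;\nu^{\nu+1/2-f_a(g)}e^{-\nu}}.
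$$
Up to a factor independent of $g$, this equals $\nu^{\iota(g)}\widehat\Gamma_g(\nu)$, where
$\widehat\Gamma_g(\nu)=\prod_a\Gamma(\nu+1-f_a(g))$ is the Gamma class. By Stirling's formula, in closed sectors avoiding the negative axis, $\Gamma^+$ has the asymptotic expansion $\Delta$ given by
$$
\Delta_g(\nu)=\exp\Bigl(\sum_a\sum_{k\geq1}\frac{B_{k+1}(f_a(g))}{k(k+1)\,\nu^k}\Bigr).
$$
The symmetry of the Bernoulli polynomials $B_{k+1}$ gives $\Delta(-\nu)^T\Delta(\nu)=1$.

\begin{theorem}[Tseng]\label{thm:Tseng}
There is an invertible formal change of variables $t=t(u)$, with $t(0)=0$, such that
\begin{equation}\label{eq:R}
R(u,\nu):=L(t(u),\nu)\,\Delta(\nu)\,\Xi\,e^{\nu U}
\end{equation}
has entries in $\cc[[\nu^{-1}]][[u]]$.
\end{theorem}

This is the genus zero case of \cite[Theorem~4.2.1]{Ts}, read on tangent spaces. Twist the theory of $BG$ by $V$ and the multiplicative class $(1+\epsilon c_1)^{-1}$. Tseng shows that the Lagrangian cone is then multiplied by $\Delta(\nu/\epsilon)$, where $\nu=-1/z$. The tangent spaces of the twisted cone are the spaces $L^{-1}H[z]$ (cf.\ \cite{Gi}). Those of the untwisted cone are the spaces $\Xi e^{\nu U}\cc^r[z]$, because the theory of $BG$ is a sum of $r$ theories of a point \cite{JK}. Give $t,u,z$ degree $1$ and $\epsilon$ degree $-1$. Then every coefficient is a monomial in $\epsilon$, and we may put $\epsilon=1$.

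From now on we regard $L$ as a function of $u$.

\begin{remark}
Here is a check on the conventions. Put ${\bf u}=\Xi U\Xi^{-1}$ and $\Delta=1+b/\nu+\cdots$. Expanding (\ref{eq:R}), we find that the Hessian of $F$ is ${\bf u}+\frac12[{\bf u},[{\bf u},b]]+O(u^3)$. This gives the known values $\lan\delta_g,\delta_g,\delta_g,\delta_g\ran=-\frac12$ for $[\cc^2/\zz_2]$ and $\lan\delta_g,\delta_g,\delta_{g^2},\delta_{g^2}\ran=-\frac13$ for $[\cc^3/\zz_3]$, where $g$ is a scalar generator.
\end{remark}

\section{Helices}

\subsection{Bilinear Relations}

Let $\mathcal{D}$ be the bounded derived category of finitely generated graded $\cc[V]\rtimes G$-modules. Write $E\lan k\ran$ for $E$ with its degrees raised by $k$. The Grothendieck group $K$ of $\mathcal{D}$ is a free $\zz[y^{\pm1}]$-module, where $y$ acts by $\lan1\ran$. The objects $\OO_i=\cc[V]\otimes\rho_i$ give a basis. We always substitute
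$$
y=e^{-2\pi\ii\nu}.
$$
Define the $\zz[y^{\pm1}]$-linear map $\Ch:K\to H[y^{\pm1}]$ by $\Ch(\OO_i)=\chi_i$. The Euler form is
$$
\chi(E,E')=\sum_k\chi\bigl(\Hom(E\lan k\ran,E')\bigr)\,y^k .
$$
By Molien's formula, for $0<|y|<1$ it equals
$$
\frac1{|G|}\sum_{g\in G}\frac{\Ch(E)(g^{-1};y^{-1})\,\Ch(E')(g;y)}{\det(1-yg)}.
$$
For ${\rm Im}\,\nu<0$, the reflection formula for the Gamma function gives
$$
\Gamma^+_{g^{-1}}(-\nu)\,\Gamma^+_g(\nu)=\det(1-yg)^{-1}.
$$
Combining the two formulas, we obtain the following relations.

\begin{proposition}\label{prop:bilinear}
For ${\rm Im}\,\nu<0$,
$$
\bigl((\Gamma^+\Ch E)(-\nu)\,,\,(\Gamma^+\Ch E')(\nu)\bigr)=\chi(E,E').
$$
\end{proposition}

\subsection{Mutations}\label{subsec:mutation}

Let $\EE=(E_1,\ldots,E_r)$ be objects of $\mathcal{D}$, let $u\in\cc^r$, and let $|\theta|<\pi/2$. We place $E_i\lan k\ran$ at the point $u_i+2\pi\ii k$ of the plane. Its \emph{height} is ${\rm Im}\bigl(e^{\ii\theta}(u_i+2\pi\ii k)\bigr)$.

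\begin{definition}
$\EE$ is a \emph{helix adapted to} $(u,\theta)$ if the following hold:
\begin{itemize}
\item[(i)] The objects $E_i\lan k\ran$ generate $\mathcal{D}$ as a triangulated category.
\item[(ii)] $\Hom(E_i,E_i)=\cc$.
\item[(iii)] If $(i,k)\neq(j,0)$, then $\Hom(E_i\lan k\ran,E_j)=0$ unless $E_i\lan k\ran$ is strictly higher than $E_j$.
\end{itemize}
\end{definition}

For fixed $\EE$ this is an open condition on $(u,\theta)$. For fixed $\EE$ and $u$, the allowed values of $\theta$ form an interval. By (i), the $E_i$ give a basis of $K$. Hence the matrix $\Ch(\EE):\cc^r\to H$ with columns $\Ch(E_i)$ is invertible for every $\nu$. The \emph{standard helix} $(\OO_1,\ldots,\OO_r)$ is adapted to $(u,0)$ whenever all $|{\rm Im}(u_i-u_j)|<2\pi$. Put
$$
\mathcal{C}=\{u\in\cc^r\;|\;u_i-u_j\notin2\pi\ii\zz\ \text{ for } i\neq j\}.
$$

Take $\theta=0$. A \emph{wall} in $\mathcal{C}$ is a locus where two heights coincide. A path is \emph{generic} if its ends lie on no wall and it crosses the walls transversally, one at a time. At a crossing, two objects $E=E_i\lan k\ran$ and $E_j$ have the same height. We label them so that
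$$
w=u_i+2\pi\ii k-u_j
$$
is a positive real number there. Suppose that $\EE$ is adapted on the side ${\rm Im}\,w>0$. Let $\EE'$ be obtained by replacing $E_j$ with
\begin{equation}\label{eq:mutation}
E_j'={\rm Cone}\bigl(\Hom(E,E_j)\otimes E\to E_j\bigr).
\end{equation}
This is the simultaneous left mutation of the adjacent pairs $(E\lan l\ran,E_j\lan l\ran)$, $l\in\zz$. Hence $\EE'$ is a helix adapted on the side ${\rm Im}\,w<0$ (cf.\ \cite{Bon}). To cross in the other direction we use the inverse operation, which is right mutation. In this way a generic path starting near $0$ carries the standard helix to a helix adapted to its endpoint.

\section{The Riemann-Hilbert Problem}

\subsection{Dependence on Parameters}

For a helix $\EE$, put
$$
B^+_\EE(\nu)=\Gamma^+(\nu)\Ch(\EE)\,e^{\nu U},\qquad
B^-_\EE(\nu)=\bigl(B^+_\EE(-\nu)^T\bigr)^{-1}.
$$
Let $\Pi^\pm_\theta$ be the closed half plane $\pm{\rm Re}(e^{-\ii\theta}\nu)\geq0$. The matrix $B^\pm_\EE$ is holomorphic and invertible on $\Pi^\pm_\theta\setminus\{0\}$.

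\begin{definition}
Let $\EE$ be adapted to $(u,\theta)$. A \emph{solution of the problem} $(\EE,u,\theta)$ is an entire function $\Lambda:\cc\to GL(H)$, with $\Lambda(0)=1$, such that the two functions
$$
Z^\pm=\Lambda B^\pm_\EE
$$
tend to the same invertible limit $\Psi$ as $\nu\to\infty$ in $\Pi^\pm_\theta$.
\end{definition}

By Liouville's theorem there is at most one solution. For two helices $\EE$ and $\EE'$, let $J_{\EE\EE'}$ be the matrix with $(i,j)$ entry
\begin{equation}\label{eq:J}
\sum_k\chi\bigl(\Hom(E_i\lan k\ran,E_j')\bigr)\,e^{-\nu(u_i+2\pi\ii k-u_j)} .
\end{equation}
Proposition~\ref{prop:bilinear} says that
\begin{equation}\label{eq:jump}
B^-_\EE(\nu)^{-1}B^+_{\EE'}(\nu)=
\begin{cases}
J_{\EE\EE'}(\nu)&\text{if }{\rm Im}\,\nu<0,\\
J_{\EE'\EE}(-\nu)^T&\text{if }{\rm Im}\,\nu>0.
\end{cases}
\end{equation}
On the ray $-\ii e^{\ii\theta}\rr_+$, a term of (\ref{eq:J}) decays exponentially when $E_i\lan k\ran$ is higher than $E_j'$. The terms with $k\geq k_0$ add up to $O(|y|^{k_0}e^{C|\nu|})$, with $C$ independent of $k_0$. So if $\EE$ is adapted to $(u,\theta)$, the jump $(B_\EE^-)^{-1}B_\EE^+$ tends to $1$ exponentially in small sectors around both ends of the line $\ell=\ii e^{\ii\theta}\rr$. The estimate is locally uniform in $u$.

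\begin{proposition}\label{prop:mero}
Let $\EE$ be adapted to $(u,\theta)$ for all $u$ in a connected open set $\Omega$. Suppose that the problem has a solution at one point of $\Omega$. Then the set where it has no solution is empty or a hypersurface. Off this set, $\Lambda$ and $\Psi$ are holomorphic in $u$, and the limits are locally uniform. Along it, $\Lambda$ and $\Psi$ are meromorphic.
\end{proposition}

\begin{proof}
We work near an arbitrary point of $\Omega$. Multiply $(B_\EE^-)^{-1}B_\EE^+-1$ by a cutoff function on $\ell$ that is $0$ for $|\nu|\leq s$ and $1$ for $|\nu|\geq s+1$. For large $s$ the product $v$ is small in the Sobolev space $W^{1,2}(\ell)$, and it depends holomorphically on $u$.

This space is a Banach algebra. It is the direct sum of two closed subalgebras, whose elements extend holomorphically to the interior of $\Pi_\theta^\pm$, continuously to the boundary, and vanish at infinity. By the implicit function theorem,
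$$
1+v=(N^-)^{-1}N^+,
$$
where $N^\pm-1$ are small elements of the two subalgebras, holomorphic in $u$. The functions $B_\EE^\pm(N^\pm)^{-1}$ agree on $\ell$ for $|\nu|>s+1$. They therefore define one invertible holomorphic function $B$ on $|\nu|>s+1$.

An entire invertible $\Lambda$ with $\Lambda(0)=1$ is a solution exactly when $\Lambda B$ is holomorphic and invertible at $\infty$. Thus a solution is a normalized trivialization of the bundle on $\mathbb{P}^1$ with transition function $B$. We apply Malgrange's theorem (\cite{Ma}; see \cite[\S I.5]{Sa}). It states that if a connected holomorphic family of bundles on $\mathbb{P}^1$ has a trivial member, then the nontrivial members form a hypersurface or the empty set, and the normalized trivialization is meromorphic.

So near each point of $\Omega$, either there are no solutions at all or the conclusion holds. Since $\Omega$ is connected, the conclusion holds everywhere.
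\end{proof}

\subsection{Crossing a Wall}

Suppose first that the same helix is adapted to $(u,\theta_1)$ and $(u,\theta_2)$. Then its jump tends to $1$ in the sectors between the two lines. Hence the two problems have the same solutions.

Next consider a wall, with $\EE$, $\EE'$ and $w$ as in (\ref{eq:mutation}). Choose a small $\theta>0$. For all $u$ close enough to the crossing point, $\EE$ is adapted to $(u,\theta)$ and $\EE'$ is adapted to $(u,-\theta)$. Put $c=\chi(\Hom(E,E_j))$. The two lines cut the plane into four sectors, and we compare the problems in each.
\begin{itemize}
\item[(i)] In the sector $|\arg\nu|\leq\pi/2-\theta$, we have $B^+_{\EE'}=B^+_\EE(1-ce^{-\nu w}I_{ij})$, and $e^{-\nu w}\to0$.
\item[(ii)] In the opposite sector, $B^-_{\EE'}=B^-_\EE(1+ce^{\nu w}I_{ji})$, and $e^{\nu w}\to0$.
\item[(iii)] In the sector $|\arg\nu+\pi/2|\leq\theta$, the problems involve $B^-_\EE$ and $B^+_{\EE'}$. These differ by $J_{\EE\EE'}$. Measure heights at the crossing point with angle $0$. There are no morphisms from an object of $\EE$ to a strictly higher object of $\EE'$. For the pair of equal height we have
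$$
\Hom(E,E_j')=0,\qquad\Hom(E_j,E)=0,\qquad\Hom(E_j,E_j')=\cc .
$$
Hence $J_{\EE\EE'}\to1$ throughout the sector.
\item[(iv)] In the remaining sector, the problems involve $B^+_\EE$ and $B^-_{\EE'}$. By (\ref{eq:jump}) these differ by $J_{\EE\EE'}(-\nu)^T$, which tends to $1$ by (iii).
\end{itemize}
We have proved the following.

\begin{proposition}\label{prop:wall}
For $u$ near the crossing point, the problems $(\EE,u,\theta)$ and $(\EE',u,-\theta)$ have the same solutions, with the same limit $\Psi$.
\end{proposition}

\subsection{Identification with Quantum Cohomology}

Take the standard helix and $\theta=0$. At $u=0$, Stirling's formula shows that $\Lambda=1$ is a solution, with $\Psi=\Xi$. By Proposition~\ref{prop:mero} there is a holomorphic solution $\Lambda(u,\nu)$ on a small ball $\bb$ around $0$. The functions $(Z^\pm)^{-1}$ are bounded for large $\nu$, uniformly on $\bb$. By Cauchy's estimates, so is each of their Taylor coefficients in $u$.

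Now consider the formal series $LB^\pm_\EE$ in $u$. Each coefficient is a finite combination, with coefficients polynomial in $\nu$, of entries of $\Gamma^+(\nu)$ or of $(\Gamma^+(-\nu)^T)^{-1}$. In the relevant half plane, each of these operators has the asymptotic expansion $\Delta$. So each coefficient of $LB^\pm_\EE$ is asymptotic to the corresponding coefficient of $R$. By Theorem~\ref{thm:Tseng} it is bounded at infinity.

It follows that every Taylor coefficient of $L\Lambda^{-1}=(LB^\pm_\EE)(Z^\pm)^{-1}$ is a bounded entire function of $\nu$. Evaluating at $\nu=0$, we conclude that
$$
L=\Lambda .
$$
In particular $L$, $t(u)$ and $F$ converge. Differentiating $Z^\pm=LB^\pm_\EE$ gives
$$
(\partial_{u_i}L)L^{-1}=(\partial_{u_i}Z^\pm)(Z^\pm)^{-1}-\nu Z^\pm I_{ii}(Z^\pm)^{-1}.
$$
The left side is entire and vanishes at $\nu=0$. By Liouville's theorem,
\begin{equation}\label{eq:flat}
\partial_{u_i}L=-\nu\,p_iL,\qquad p_i=\Psi I_{ii}\Psi^{-1}.
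\end{equation}
Comparing with (\ref{eq:L}), we see that multiplication by $\partial t/\partial u_i$ is the projector $p_i$. Thus the $u_i$ are canonical coordinates. Moreover (\ref{eq:L}) gives $Z^-(-\nu)^TZ^+(\nu)=1$, so the columns $\Psi_i$ of $\Psi$ are orthonormal.

Propositions~\ref{prop:mero} and~\ref{prop:wall} continue $L$ and $\Psi$ meromorphically along any generic path. They also apply near a point of $\mathcal{C}$ on several walls. Indeed, a helix adapted to a nearby generic point can be mutated, by varying $\theta$, into one adapted to $(u,\theta)$ on a whole neighborhood; the proof of Proposition~\ref{prop:wall} is unchanged when the angle $0$ is replaced by another. Hence $L$ and $\Psi$ continue along every path in $\mathcal{C}$. We summarize.

\begin{theorem}\label{thm:main}
Let $G\subset SL(n,\cc)$ be any finite subgroup.
\begin{itemize}
\item[(i)] The potential $F$ of $[\cc^n/G]$ converges near the origin, and $L$ is entire in $\nu$.
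\item[(ii)] As functions of the canonical coordinates, $t$, $F$, $L$ and the quantum product extend meromorphically to the universal cover of $\mathcal{C}$.
\item[(iii)] Let a generic path from $\bb$ carry the standard helix to $\EE$. Near its endpoint, and off a hypersurface, the continuation of $L$ is the unique solution of the problem $(\EE,u,0)$. In particular the flat sections $s_i=L\,\Gamma^+\Ch(E_i)$ satisfy
\begin{align*}
e^{\nu u_i}s_i(\nu)&\longrightarrow\Psi_i
&&\text{as $\nu\to\infty$ with ${\rm Re}\,\nu\geq0$},\\
(s_i(-\nu),s_j(\nu))&=\chi(E_i,E_j)
&&\text{for ${\rm Im}\,\nu<0$}.
\end{align*}
\end{itemize}
\end{theorem}

\section{The Difference Equation}

Let $\Theta(\nu)$ be the operator that multiplies $\delta_g$ by
$$
\Theta_g(\nu)=\Bigl(\frac{\nu+1}{\nu}\Bigr)^{\iota(g)}\prod_a(\nu+1-f_a(g)).
$$
The functional equation of the Gamma function gives
\begin{equation}\label{eq:shift}
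\Gamma^+(\nu+1)=\sigma(\nu)\,\Theta(\nu)\,\Gamma^+(\nu),
\end{equation}
where $\sigma(\nu)=\nu^{-n}(1+O(\nu^{-1}))$ is a scalar. The same equation holds for $\Delta$. Define
$$
A(u,\nu)=L(u,\nu+1)\,\Theta(\nu)\,L(u,\nu)^{-1}.
$$
Its only singularity in the finite $\nu$-plane is a pole at $0$, of order less than $n$. By (\ref{eq:R}), as a formal series in $u$,
\begin{equation}\label{eq:AR}
\sigma(\nu)A(\nu)=R(\nu+1)\,e^{-U}R(\nu)^{-1}.
\end{equation}
The leading coefficient of $R$ is $\Psi$. So $A$ contains no power of $\nu$ above $\nu^n$, and the coefficient of $\nu^n$ is $\Psi e^{-U}\Psi^{-1}$. These facts persist under continuation. Together with (\ref{eq:flat}) they give a finite system of differential equations.

\begin{proposition}\label{prop:A}
On the universal cover of $\mathcal{C}$, $A$ is a Laurent polynomial $\sum_{k=1-n}^nA_k(u)\nu^k$. It satisfies
$$
A_n=\sum_ie^{-u_i}p_i,\qquad
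\partial_{u_i}A=\nu Ap_i-(\nu+1)p_iA .
$$
\end{proposition}

\begin{corollary}\label{cor:genus}
The genus $h$ potentials $F_h$ of $[\cc^n/G]$ for $h\geq2$, and the form $dF_1$, converge near the origin. They extend meromorphically to the universal cover of $\mathcal{C}$.
\end{corollary}

\begin{proof}
Write $R=\Psi(1+R_1/\nu+\cdots)$. The terms of order $\nu^{-k}$ in (\ref{eq:AR}) determine $[e^{-U},R_k]$ from $A$, $\Psi$ and the earlier $R_j$. The diagonal terms of order $\nu^{-k-1}$ then determine the diagonal of $R_k$. So each $R_k$ is a rational expression in $A$, $\Psi$ and the $e^{u_i}$. It therefore converges and extends meromorphically.

We use Givental's formula \cite{Gi}, proved by Teleman \cite{Te} for all semisimple cohomological field theories with flat unit. It expresses $F_h$ and $dF_1$ rationally in the coefficients of a series $\widetilde R=\Psi+O(\nu^{-1})$ for which $\widetilde Re^{-\nu U}$ solves (\ref{eq:flat}). Any such series is $R$ times a diagonal series independent of $u$.
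\end{proof}

\section{Monodromy}

\subsection{Integrality}

Consider a generic path from $u^0\in\bb$ to a point $u^0+c$. We allow the coordinates, and the objects of the helix, to be renumbered at the endpoint. Let $L'$ be the continuation of $L$, and let $\EE$ be the helix at the endpoint.

\begin{definition}
The path is a \emph{loop} if, for $u$ in a nonempty open set near $u^0$,
\begin{equation}\label{eq:loop}
L'(u+c,\nu)=m(u,\nu)\,L(u,\nu)\,M(\nu).
\end{equation}
Here $m$ and $m^{-1}$ are polynomial in $\nu^{-1}$ and holomorphic in $u$, we have $m(-\nu)^Tm(\nu)=1$, and $M$ is independent of $u$. We call $M$ the \emph{monodromy}.
\end{definition}

In other words, $m$ is an isomorphism between the quantum connections, with their pairings, at the two ends of the path.

\begin{theorem}\label{thm:monodromy}
For every loop there are $c_0\in\cc$ and $k_i\in\zz$ with $c_i=c_0+2\pi\ii k_i$. There is also a $\zz[y^{\pm1}]$-linear automorphism $\Phi$ of $K$, preserving the Euler form, such that
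$$
M\,\Gamma^+\Ch(x)=e^{-c_0\nu}\,\Gamma^+\Ch(\Phi x)\quad(x\in K),
\qquad\Phi[E_i]=\pm[\OO_i\lan k_i\ran].
$$
\end{theorem}

\begin{proof}
The plan is to show that $M$ respects the difference equation, and then to use periodicity in $\nu$.

\emph{Step 1.} Let $A'$, $\Psi'$ and $p_i'$ be the continuations of $A$, $\Psi$ and $p_i$, evaluated at $u+c$. By (\ref{eq:flat}) and (\ref{eq:loop}), $p_i'=m(\infty)\,p_i\,m(\infty)^{-1}$. Put
$$
D(u,\nu)=A(\nu)^{-1}\,m(\nu+1)^{-1}A'(\nu)\,m(\nu).
$$
By Proposition~\ref{prop:A}, $D$ is rational in $\nu$, and $D(u,\infty)=\sum e^{-c_i}p_i$. Its determinant is independent of $\nu$, because $\det L=e^{-\nu\sum u_i}$ and $\det m$ is independent of $\nu$. By (\ref{eq:loop}),
$$
D=LD_1L^{-1},\qquad D_1(\nu)=\Theta(\nu)^{-1}M(\nu+1)\Theta(\nu)M(\nu)^{-1}.
$$
This formula extends $D$ to all $u\in\bb$.

Let $q(\nu)$ be a polynomial clearing the finitely many poles of $D_1$. Then $qD$ is holomorphic on $\bb\times\cc$. It is a polynomial in $\nu$ of degree at most $\deg q$ for $u$ in an open set, and hence for all $u\in\bb$. In particular $D_1=D(0,\nu)$ is rational, and $D$ has an expansion with entries in $\cc[[\nu^{-1}]][[u]]$.

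\emph{Step 2.} We show that $D_1$ is a constant scalar. Put $D_0=(\Delta\Xi)^{-1}D_1\Delta\Xi$. By (\ref{eq:R}),
$$
e^{-\nu U}D_0e^{\nu U}=R^{-1}DR .
$$
The right side has no positive power of $\nu$ at any order in $u$. This forces $D_0$ to be diagonal. Its entries are eigenvalues of the rational matrix $D_1$, so they are convergent series in $\nu^{-1}$.

The operator $\Xi D_0\Xi^{-1}$ is diagonal in the basis of characters. It is therefore convolution with a class function $\kappa$, whose values are convergent series. The value of $D_1\delta_1$ at $g$ is $\kappa(g)\Delta_g/\Delta_1$. Suppose that $\kappa(g)\neq0$ for some $g\neq1$. Then $\phi=\Delta_g/\Delta_1$ converges near infinity. By (\ref{eq:shift}),
$$
\phi(\nu+1)/\phi(\nu)=\Theta_g(\nu)/\Theta_1(\nu).
$$
This equation extends $\phi$ meromorphically from a right half plane to all of $\cc$, so $\phi$ is rational. The left side then has total order zero on every coset of $\zz$. But some $f_a(g)$ is nonzero, and the right side has positive total order on $f_a(g)+\zz$. This is a contradiction.

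Thus $\kappa$ is supported at the identity, and $D_1$ is a scalar. Its determinant is constant, so $D_1=e^{-c_0}$ for some $c_0\in\cc$. The value of $D$ at infinity gives $c_i=c_0+2\pi\ii k_i$.

\emph{Step 3.} By Step 2 and (\ref{eq:shift}), the function
\begin{equation}\label{eq:Phi}
\Phi(\nu)=e^{c_0\nu}\,\Gamma^+(\nu)^{-1}M(\nu)\Gamma^+(\nu)
\end{equation}
has period $1$ on ${\rm Re}\,\nu>0$. So does
$$
W=\Xi^{-1}\,\Phi\,\Ch(\EE)\,{\rm diag}(y^{-k_1},\ldots,y^{-k_r}).
$$
Choose $u$ so that $L'$ solves the problem $(\EE,u+c,0)$, with associated function $Z'^+$. As $\nu\to\infty$ in the right half plane,
$$
e^{-\nu U}We^{\nu U}=(Z^+)^{-1}m^{-1}Z'^+\longrightarrow
\Psi^{-1}m(\infty)^{-1}\Psi'=:W_0 .
$$
The limit $W_0$ is orthogonal and commutes with every $I_{ii}$. It is therefore diagonal with entries $\pm1$.

The coefficient of $y^k$ in $(W-W_0)_{ij}$ is an integral over the segment from $1+\ii s$ to $2+\ii s$, for any real $s$. As $s\to\pm\infty$, this integral is
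$$
o\bigl(e^{-s({\rm Im}(u_i-u_j)+2\pi k)}\bigr).
$$
For a suitable choice of sign the bound tends to $0$. Hence $W=W_0$, which means that $\Phi\Ch(E_i)=\pm y^{k_i}\chi_i$. So $\Phi$ takes one basis of $K$ to another. Finally, $M(-\nu)^TM(\nu)=1$ by (\ref{eq:L}) and (\ref{eq:loop}). Proposition~\ref{prop:bilinear} now shows that $\Phi$ preserves $\chi$.
\end{proof}

\begin{remark}\label{rem:lift}
The derived endomorphism algebra of $\bigoplus_iE_i$, with its internal grading, is derived equivalent to $\cc[V]\rtimes G$. For a loop, the theorem says that the two algebras have the same Euler matrix, up to shifts. To lift $\Phi$ to an autoequivalence matching the two helices, one would have to show that the algebras are quasi-isomorphic after these shifts. We know this only in special cases, such as the next one.
\end{remark}

\subsection{Spherical Twists}

Let $S=\OO_0\otimes\rho_1$ be the simple module of degree $0$ attached to an irreducible representation $\rho_1$. Assume that
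\begin{equation}\label{eq:spherical}
\rho_1\text{ does not occur in }\textstyle\bigwedge^kV^*\otimes\rho_1\text{ for }0<k<n.
\end{equation}
Then $S$ is spherical, and the twist
$$
T_S(x)={\rm Cone}\Bigl(\bigoplus_k\Hom(S\lan k\ran,x)\otimes S\lan k\ran\to x\Bigr)
$$
is an autoequivalence of $\mathcal{D}$ \cite{ST}. It fixes $\OO_j$ for $j\neq1$.

Choose a general $u^0\in\bb$ at which $u_1$ has the smallest real part and the largest imaginary part. Move $u_1$ vertically by $2\pi\ii n$. The object $\OO_1$ is mutated through the objects $\OO_j\lan k\ran$ with $j\neq1$ and $1\leq k\leq n$, and the other objects are unchanged. Let $\mathcal{A}$ be the subcategory generated by these $\OO_j\lan k\ran$. The result $E_1$ is characterized by $\Hom(\mathcal{A},E_1)=0$, together with a morphism $\OO_1\to E_1$ whose cone lies in $\mathcal{A}$.

Consider the truncated Koszul complex
$$
\textstyle\bigwedge^{n-1}V^*\otimes\OO_1\lan n-1\ran\to\cdots\to
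V^*\otimes\OO_1\lan1\ran\to\OO_1 .
$$
By (\ref{eq:spherical}), all its terms except the last lie in $\mathcal{A}$. It is a nonsplit extension of $S$ by $\OO_1\lan n\ran[n-1]$, and neither of these receives a morphism from $\mathcal{A}$. So this complex is $E_1$, and
$$
E_1=T_S(\OO_1)\lan n\ran[n-1].
$$

Let $[T_S]$ denote the action of $T_S$ on $H[y^{\pm1}]$, and put $M=\Gamma^+[T_S]^{-1}(\Gamma^+)^{-1}$. Since $\Ch(S)(g)=\chi_1(g)\det(1-yg)$, we have
$$
M^{-1}a=a-(-y)^{-n}\bigl(\chi_1,(\Gamma^+)^{-1}a\bigr)\,\Gamma^+\Ch(S).
$$
The functions $1/\widehat\Gamma_g$ and $\widehat\Gamma_g\det(1-yg)$ are entire, and $\det M=\pm y^n$. Hence $M^{\pm1}$ are holomorphic on $\cc^*$ and meromorphic at $0$. Proposition~\ref{prop:bilinear} gives $M(-\nu)^TM(\nu)=1$.

Put $c=(2\pi\ii n,0,\ldots,0)$. By construction, $MB^\pm_\EE$ at $u+c$ equals the standard $B^\pm$ at $u$, up to the sign of one column. By Theorem~\ref{thm:main}, for general $u$ the matrix $m=L'(u+c)M^{-1}L(u)^{-1}$ and its inverse are bounded at $\nu=\infty$. They are therefore polynomial in $\nu^{-1}$. We have proved the following.

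\begin{theorem}\label{thm:twist}
If (\ref{eq:spherical}) holds, then the path above is a loop, and its monodromy is induced by the autoequivalence $T_S^{-1}$.
\end{theorem}

For example, the theorem applies to the trivial representation of every irreducible subgroup of $SL(3,\cc)$. It applies to all the $\rho_i$ if $G$ contains the center of $SL(n,\cc)$.

\section{Crepant Resolutions}\label{sec:HL}

Let $\mu:Y\to V/G$ be a $T$-equivariant projective crepant resolution, and let $\omega\in H^2_T(Y)$ be the class of an equivariant ample line bundle. The conjecture of \cite{BG} concerns the following relation between $Y$ and $[V/G]$.

\begin{definition}
A \emph{linear identification} consists of a graded $\cc[\lambda]$-linear isometry $H[\lambda]\cong H^*_T(Y)$ and a path in $H$ starting at $0$. At $\lambda=1$ they must have these properties:
\begin{itemize}
\item[(i)] The quantum product of $Y$, with Novikov variables set to $1$, converges absolutely on a domain near the large radius limit that is stable under translation by $\ii\rr\omega$.
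\item[(ii)] The product $\star$ continues analytically along the path.
\item[(iii)] An affine map, whose linear part is the given isometry, identifies this continuation with the quantum product of $Y$ near a point of that domain.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:HL}
If a linear identification exists, then $\iota(g)=\iota(g^{-1})$ for all $g\in G$.
\end{theorem}

\begin{proof}
We identify $H[\lambda]$ with $H_T^*(Y)$.

\emph{Step 1: a loop.} By the divisor equation, the product of $Y$ is invariant under translation by $2\pi\ii\omega$. Follow the given path, move by $2\pi\ii\omega$, and return along the translate of the path. We arrive at a translate of the original germ. A small perturbation makes this path avoid the nonsemisimple locus and become a generic path in $\mathcal{C}$. It is a loop with $m=1$. Its monodromy $M$ is entire, and (\ref{eq:L}) gives
$$
M(0)=1,\qquad
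\partial_\nu M(0)=-\int_0^{2\pi\ii}(\omega\,\star_{\tau+s\omega})\,ds=-2\pi\ii\,(\omega\,\cup).
$$
Here $\tau$ is the point where the translation starts. The terms with nonzero curve class $\beta$ integrate to zero, because they carry the factor $e^{s\,\omega\cdot\beta}$.

\emph{Step 2: reality.} In the basis $\{\delta_g\}$, formula (\ref{eq:Phi}) reads
$$
\Phi_{gh}(\nu)=e^{c_0\nu}\,\nu^{\iota(h)-\iota(g)}M_{gh}(\nu)\,
\widehat\Gamma_h(\nu)/\widehat\Gamma_g(\nu).
$$
So an off-diagonal entry $\Phi_{gh}(0)$ vanishes unless $\iota(g)>\iota(h)$. If $\iota(g)=\iota(h)+1$, it is a nonzero multiple of $N_{gh}$, where $N$ is the matrix of $\omega\,\cup$ modulo $\lambda$.

By Theorem~\ref{thm:monodromy}, $\Phi(0)$ preserves the lattice of virtual characters. It therefore commutes with the conjugate linear involution that fixes the characters, namely $\delta_g\mapsto\delta_{g^{-1}}$. Hence $N_{gh}\neq0$ implies both $\iota(g)>\iota(h)$ and $\iota(g^{-1})>\iota(h^{-1})$. By (\ref{eq:age}),
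\begin{equation}\label{eq:drop}
N_{gh}\neq0\quad\Longrightarrow\quad d(g)\leq d(h)-2 .
\end{equation}

For an integer $s\geq0$, let $H_s$ be the set of $a\in H[\lambda]$ with $\lambda^s(a,b)\in\cc[\lambda]$ for all $b\in H[\lambda]$. It is stable under the self-adjoint operator $\omega\,\cup$. For $a,b\in H_s$ put
$$
Q_s(a,b)=\lambda^s(a,b)\big|_{\lambda=0}.
$$
By (\ref{eq:pairing}), $H_s$ is spanned over $\cc[\lambda]$ by the classes $\lambda^{\max(d(g)-s,0)}\delta_g$. The form $Q_s$ depends only on the coefficients, modulo $\lambda$, of the $\delta_g$ with $d(g)=s$. So (\ref{eq:drop}) gives
\begin{equation}\label{eq:vanish}
Q_s(\omega\cup a,b)=0\qquad\text{for all }a,b\in H_s .
\end{equation}

\emph{Step 3: $\mu$ is semismall.} Consider irreducible closed subvarieties $X\subset V/G$. Write $s=\dim X$, and let $f$ be the dimension of the fiber over a general point of $X$. Choose $X$ so that $e=2f+s-n$ is maximal, and suppose that $e>0$. By maximality, $X$ is a component of the locus where the fiber dimension is at least $f$. So $X$ is $T$-invariant. So are the components $Y_1,\ldots,Y_l$ of $\mu^{-1}(X)$ that dominate $X$ and have dimension $f+s$.

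The equivariant Borel-Moore homology of $X$ vanishes above degree $2s$. Pushing forward to $X$ therefore shows that $[Y_j]\in H_s$. Likewise
$$
\mu_*\bigl(\omega^e\cdot[Y_i]\cdot[Y_j]\bigr)=b_{ij}[X],
$$
where $b_{ij}$ is the corresponding intersection number over a slice transverse to $X$ at a general point $x$. The equivariant integral of $[X]$ is a positive multiple of $\lambda^{-s}$. So (\ref{eq:vanish}) forces all $b_{ij}$ to vanish.

On the other hand, $R\mu_*\qq[n]$ is a direct sum of shifts $P_k[-k]$ of semisimple perverse sheaves, with $|k|\leq e$, and $\omega^k:P_{-k}\to P_k$ is an isomorphism \cite{BBD,dCM}. By the support conditions, only the summands of $P_e$ with support $X$ contribute to $H^{2f}(\mu^{-1}(x))$. Dually, the summands of $P_{-e}$ with support $X$ give $H_{2f}(\mu^{-1}(x))$. Hence the form $\omega^e\cdot\alpha\cdot\alpha'$ on $H_{2f}(\mu^{-1}(x))$ is nondegenerate.

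As $x$ varies, the monodromy permutes the components of the fiber, so it is finite. The form thus remains nondegenerate on the invariant subspace. That subspace is nonzero and is spanned by the fibers of the $Y_j$. So some $b_{ij}\neq0$, a contradiction. Therefore $\mu$ is semismall.

\emph{Step 4.} Let $g\in G$, and let $x$ be the image of a general point of $V^g$. By the local McKay correspondence \cite{Bat,DL}, the Hodge-Deligne polynomial of $\mu^{-1}(x)$ is $\sum(uv)^{\iota(h)}$, summed over the conjugacy classes of the stabilizer. So the fiber has dimension at least $\iota(g)$ and at least $\iota(g^{-1})$. By Step 3, both ages are at most $(n-d(g))/2$. By (\ref{eq:age}) they are equal.
\end{proof}

The groups $(\zz_5)^2\subset SL(3,\cc)$ at the most singular points of the mirror quintic illustrate Theorems~\ref{thm:twist} and~\ref{thm:HL}. All twenty-five characters satisfy (\ref{eq:spherical}), so each gives a loop. With $\zeta=e^{2\pi\ii/5}$, the element ${\rm diag}(\zeta,\zeta,\zeta^3)$ has age $1$ and its inverse has age $2$. Hence no projective crepant resolution of this local model admits a linear identification.

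\begin{thebibliography}{CCIT}

\bibitem[Bat]{Bat} V. Batyrev: Non-Archimedean integrals and stringy Euler numbers of log-terminal pairs, {\it J. Eur. Math. Soc.} {\bf 1} (1999), 5--33.

\bibitem[BC]{BC} A. Bayer and C. Cadman: Quantum cohomology of $[\cc^N/\mu_r]$, {\it Compos. Math.} {\bf 146} (2010), 1291--1322.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne: Faisceaux pervers, {\it Ast\'erisque} {\bf 100} (1982).

\bibitem[Bi]{Bi} G.D. Birkhoff: The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations, {\it Proc. Amer. Acad. Arts Sci.} {\bf 49} (1913), 521--568.

\bibitem[Bon]{Bon} A. Bondal: Representations of associative algebras and coherent sheaves, {\it Math. USSR Izv.} {\bf 34} (1990), 23--42.

\bibitem[Bor]{Bor} A. Borodin: Isomonodromy transformations of linear systems of difference equations, {\it Ann. of Math.} {\bf 160} (2004), 1141--1182.

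\bibitem[BS]{BS} T. Bridgeland and D. Stern: Helices on del Pezzo surfaces and tilting Calabi-Yau algebras, {\it Adv. Math.} {\bf 224} (2010), 1672--1716.

\bibitem[BM]{BM} A. Brini and J. Ma: Integral and higher-genus quantum McKay correspondence in type D, arXiv:2610.22359.

\bibitem[BGh]{BGh} J. Bryan and A. Gholampour: The quantum McKay correspondence for polyhedral singularities, arXiv:0803.3766.

\bibitem[BG]{BG} J. Bryan and T. Graber: The crepant resolution conjecture, math.AG/0610129.

\bibitem[CR1]{CR1} W. Chen and Y. Ruan: A new cohomology theory of orbifold, math.AG/0004129.

\bibitem[CR2]{CR2} W. Chen and Y. Ruan: Orbifold Gromov-Witten theory, math.AG/0103156.

\bibitem[CCIT]{CCIT} T. Coates, A. Corti, H. Iritani and H.-H. Tseng: Computing genus-zero twisted Gromov-Witten invariants, {\it Duke Math. J.} {\bf 147} (2009), 377--438.

\bibitem[CIJ]{CIJ} T. Coates, H. Iritani and Y. Jiang: The crepant transformation conjecture for toric complete intersections, {\it Adv. Math.} {\bf 329} (2018), 1002--1087.

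\bibitem[CIT]{CIT} T. Coates, H. Iritani and H.-H. Tseng: Wall-crossings in toric Gromov-Witten theory I: crepant examples, math.AG/0611550.

\bibitem[CoR]{CoR} T. Coates and Y. Ruan: Quantum cohomology and crepant resolutions: a conjecture, arXiv:0710.5901.

\bibitem[CV]{CV} G. Cotti and A. Varchenko: Equivariant quantum differential equation and qKZ equations for a projective space: Stokes bases as exceptional collections, Stokes matrices as Gram matrices, and B-Theorem, arXiv:1909.06582.

\bibitem[dCM]{dCM} M.A. de Cataldo and L. Migliorini: The Hodge theory of algebraic maps, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 38} (2005), 693--750.

\bibitem[DL]{DL} J. Denef and F. Loeser: Motivic integration, quotient singularities and the McKay correspondence, {\it Compositio Math.} {\bf 131} (2002), 267--290.

\bibitem[Du]{Du} B. Dubrovin: Geometry and analytic theory of Frobenius manifolds, {\sl Proceedings of the ICM (Berlin, 1998)}, Vol.~II, 315--326.

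\bibitem[GGI]{GGI} S. Galkin, V. Golyshev and H. Iritani: Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, {\it Duke Math. J.} {\bf 165} (2016), 2005--2077.

\bibitem[Gi]{Gi} A. Givental: Gromov-Witten invariants and quantization of quadratic Hamiltonians, {\it Mosc. Math. J.} {\bf 1} (2001), 551--568; and Symplectic geometry of Frobenius structures, math.AG/0305409.

\bibitem[Hu]{Hu} X. Hu: The quantum McKay correspondence for singularities of type D, {\it Adv. Math.} (2013).

\bibitem[Ir1]{Ir1} H. Iritani: An integral structure in quantum cohomology and mirror symmetry for toric orbifolds, {\it Adv. Math.} {\bf 222} (2009), 1016--1079.

\bibitem[Ir2]{Ir2} H. Iritani: Ruan's conjecture and integral structures in quantum cohomology, {\it Adv. Stud. Pure Math.} {\bf 59} (2010), 111--166.

\bibitem[JKK]{JKK} T. Jarvis, R. Kaufmann and T. Kimura: Stringy $K$-theory and the Chern character, {\it Invent. Math.} {\bf 168} (2007), 23--81.

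\bibitem[JK]{JK} T. Jarvis and T. Kimura: Orbifold quantum cohomology of the classifying space of a finite group, {\it Contemp. Math.} {\bf 310} (2002), 123--134.

\bibitem[Kr]{Kr} I. Krichever: Analytic theory of difference equations with rational and elliptic coefficients and the Riemann-Hilbert problem, {\it Russian Math. Surveys} {\bf 59} (2004), 1117--1154.

\bibitem[Ma]{Ma} B. Malgrange: Sur les d\'eformations isomonodromiques I, {\sl Math\'ematique et Physique}, Progr. Math. 37, Birkh\"auser, 1983, 401--426.

\bibitem[PT]{PT} R. Pandharipande and H.-H. Tseng: The Hilb/Sym correspondence for $\cc^2$: descendents and Fourier-Mukai, {\it Math. Ann.} {\bf 375} (2019), 509--540.

\bibitem[PP]{PP} B.D. Park and M. Poddar: The Chen-Ruan cohomology ring of mirror quintic, math.AG/0210185.

\bibitem[Ru]{Ru} Y. Ruan: Cohomology ring of crepant resolutions of orbifolds, math.AG/0108195.

\bibitem[Sa]{Sa} C. Sabbah: {\sl Isomonodromic Deformations and Frobenius Manifolds}. Springer, 2007.

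\bibitem[ST]{ST} P. Seidel and R. Thomas: Braid group actions on derived categories of coherent sheaves, {\it Duke Math. J.} {\bf 108} (2001), 37--108.

\bibitem[Te]{Te} C. Teleman: The structure of 2D semi-simple field theories, {\it Invent. Math.} {\bf 188} (2012), 525--588.

\bibitem[Ts]{Ts} H.-H. Tseng: Orbifold quantum Riemann-Roch, Lefschetz and Serre, {\it Geom. Topol.} {\bf 14} (2010), 1--81.

\end{thebibliography}
\end{document}
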